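\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\db}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Dulac's problem in dimension three]{Dulac's problem for absolutely isolated singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\xi$ be a real analytic vector field with a singular point at $0\in\R^3$. Suppose that, after blowing-ups, zero is at most a simple eigenvalue at each singular point. This holds for every absolutely isolated singularity. We prove that the cycles of $\xi$ in a small ball form finitely many continuous families shrinking to the origin. In particular, limit cycles cannot collapse to $0$. Polycycles, resonances, saddle-nodes and dicritical components are all allowed. The proof constructs an o-minimal structure containing the passages near three-dimensional saddles and saddle-nodes.
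\end{abstract}
\maketitle

\section{Introduction and statements}

Dulac's problem asks whether a sequence of limit cycles of an analytic vector field can shrink to a singular point. Here a \emph{cycle} is a non-constant periodic orbit, and it is a \emph{limit cycle} if some neighborhood of it contains no other cycle. In the plane this cannot happen, by the theorem of \'Ecalle and Ilyashenko \cite{Eca,Ily}. The difficulty lies in the polycycles, made of saddles and saddle-nodes, that appear when the singularity is blown up.

In higher dimensions a polynomial vector field may have infinitely many limit cycles, near a horseshoe or a separatrix loop (see \cite{BZ}). Such examples say nothing about cycles shrinking to a point. For that question in $\R^3$, the positive results known to us concern \emph{Hopf singularities}, with eigenvalues $\pm bi,c$ and $b\ne0$. They are due to Aulbach \cite{Aul} when $c\neq0$, and to Corral, Mart\'in Vega and Sanz \cite{CMS} when $c=0$ and the singularity is isolated. No polycycle appears in these cases, and all return maps are analytic.

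In this paper we treat singularities of arbitrary multiplicity, with polycycles.

\begin{definition}
Let $\xi$ be an analytic vector field near $0\in\R^3$ with $\xi(0)=0$. A \emph{reduction} of $\xi$ is a proper analytic map $\pi:M\to U$ from a manifold with corners, with boundary $E$, onto a neighborhood of $0$, such that:
\begin{enumerate}[(a)]
\item $\pi(E)$ is an invariant set of dimension at most one containing $0$, and $\pi$ maps $M\setminus E$ diffeomorphically onto $U\setminus\pi(E)$;
\item near each $p\in\pi^{-1}(0)$ there is an analytic vector field $\xi_p$ which, off $E$, is a positive multiple of $\pi^*\xi$.
\end{enumerate}
The reduction is \emph{mild} if zero is at most a simple eigenvalue of $D\xi_p(p)$ whenever $\xi_p(p)=0$.
\end{definition}

The \emph{radius} of a cycle is the maximum of $|x|$ on it. Following \cite{CMS}, the \emph{cycle-locus} $\mathcal C_\eps$ is the union of the cycles of radius less than $\eps$.

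\begin{theorem}[Structure of the cycle-locus]\label{main}
Suppose that $\xi$ has a mild reduction. For small $\eps>0$, the set $\mathcal C_\eps$ is a finite, possibly empty, disjoint union of invariant sets of the following two kinds:
\begin{enumerate}[(i)]
\item surfaces homeomorphic to $\mathbb S^1\times(0,\eps)$;
\item open sets homeomorphic to $\mathbb S^1\times(0,\eps)\times(0,1)$.
\end{enumerate}
The circles $\mathbb S^1\times\{\mathrm{point}\}$ correspond to cycles, and the coordinate in $(0,\eps)$ is the radius.
\end{theorem}

\begin{corollary}\label{dulac}
Some neighborhood of $0$ contains no limit cycle of $\xi$ in each of these cases:
\begin{enumerate}[(a)]
\item $\xi$ has a mild reduction;
\item $0$ is an \emph{absolutely isolated} singularity, that is, the singular points of the complexified foliation are isolated and remain so under any finite sequence of blowing-ups at singular points;
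\item the lowest homogeneous part of $\xi$ vanishes only at $0$, and the vector field that it induces on the sphere has no singular point with nilpotent linear part.
\end{enumerate}
\end{corollary}

The class in (b) was introduced by Camacho, Cano and Sad \cite{CCS}. We do not ask the blowing-ups to be non-dicritical.

\begin{example}
Almost every orbit of Euler's field $yz\,\partial_x-2zx\,\partial_y+xy\,\partial_z$ is a cycle. Add to it any analytic terms of order at least three. After one blowing-up the divisor carries four singular points with eigenvalues $(\pm i\sqrt2,0)$ and two with eigenvalues $(1,-1,0)$. The last two are joined by four connections, and in general they are resonant saddle-nodes. The reduction is mild, so no such perturbation has limit cycles near $0$.
\end{example}

We do not settle Dulac's problem for all singularities in $\R^3$. When the singular set has codimension at least two, Panazzolo's theorem \cite{Pan} gives a reduction in which zero is at most a \emph{double} eigenvalue. The case of a double zero, which includes singular perturbation problems, remains open. It is the only case that mildness excludes.

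The analytic part of the proof is the following result. The passage maps are defined in Section~\ref{models}.

\begin{theorem}\label{omin}
The real field, expanded by the restricted analytic functions, the exponential, and the passage maps of all three-dimensional saddles with real spectrum, curves of saddles and prepared saddle-nodes, is o-minimal.
\end{theorem}

The real dynamics near a reduced three-dimensional singularity has been studied in \cite{ACR} under Morse--Smale type conditions, and in \cite{AS} for hyperbolic reductions without polycycles. O-minimality is known for multisummable series in a non-singular direction \cite{DS} and for non-resonant planar saddles \cite{KRS}. The recent preprint \cite{OAI} announces uniform bounds for limit cycles of planar polynomial fields. We use none of its results, but we borrow from it the ideas of free and dependent scales, trees of expansions, nested complex domains and weighted Cauchy corrections. These go back in turn to Ilyashenko's cochains \cite{Ily}, \'Ecalle's lateral sums \cite{Eca}, the relative Watson lemma \cite{MR} and the asymptotically holomorphic functions of \cite{BV}. Our monomialization adapts the weighted blowing-ups of \cite{ATW,McQ}.

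\medskip
The plan is as follows. Section~2 sets up expansions in several exponential scales. Section~3 defines a class of \emph{tame} functions and shows that they are determined by their expansions. The complex analysis is done in one variable only, on test curves. Section~4 monomializes tame functions. Section~5 shows that passage maps are tame and proves Theorem~\ref{omin}. The flow near a focus is never o-minimal, and a cycle in space may turn many times before closing. Sections~6 and~7 deal with these two difficulties. In the latter a linking number replaces the Jordan curve theorem.

\section{Scales and asymptotic expansions}

We replace sequences by points of an ultrapower ${}^*\R$ over $\mathbb N$. Functions and the constants $c>0$, $C$, $N$ are standard, and are evaluated at nonstandard points. We write $a\ll b$ if $a/b$ is infinitesimal, and $a\asymp b$ if $a=O(b)$ and $b=O(a)$. An estimate valid at each point of a countable decreasing intersection of standard sets holds uniformly on one of these sets.

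\subsection{Charts}
A \emph{chart} has real parameters $b$, complex parameters $u$, and \emph{scales} $X_1,\dots,X_m$. We put $X_0=1$. A \emph{form} is a real linear combination of $X_1,\dots,X_m$. Its \emph{level} is the last index with a non-zero coefficient, and it is \emph{positive} if that coefficient is. This orders the forms. A quantity is \emph{$j$-small} if it is $O(e^{-c|X_j|})$.

We define sets $D_j$ and algebras $E_j$ recursively. The set $D_0$ consists of the infinitesimal $(b,u)$, and $E_0$ consists of the holomorphic germs at the origin. Let $j\geq1$.
\begin{itemize}
\item The scale $X_j$ is either \emph{free}, that is, a new real coordinate, or \emph{dependent}: $X_j=\exp(\ell_j+\beta_j)$. Here $\ell_j$ is a positive form of level $<j$, and $\beta_j\in E_{j-1}$ is finite (see below) and independent of $u$. The forms $\ell_j$ must increase strictly with $j$. We also require $\Re X_j>0$ and $\Im X_j=O(1)$ on $D_{j-1}$.
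\item If $X_j$ is dependent, $D_j=D_{j-1}$. If $X_j$ is free, $D_j$ is the set of points over $D_{j-1}$ where $X_j\gg|X_{j-1}|$, and $X_j\ll|e^{\ell_n}|$ for all dependent $n>j$ with $\ell_n$ of level $<j$. The \emph{$j$-tube} is the set of complex points at $j$-small distance from $D_j$.
\item An element of $E_j$ is a function $F$, holomorphic and $O(e^{C|X_j|})$ on the $j$-tube, together with an expansion
\[
F=\sum_{a<N}F_a\,e^{-aX_j}+O(e^{-N|X_j|})\quad\text{on }D_j,\text{ for every }N.
\]
The coefficients $F_a$ belong to $E_{j-1}$, the exponents $a$ are real, and each sum is finite.
\end{itemize}
Coefficients may take complex values at real points. The \emph{nodes} of $F$ are $F$, its coefficients, their coefficients, and so on. We regard $E_{j-1}$ as a subalgebra of $E_j$.

If $F=F^{(j)}\in E_j$ has no negative exponents, its \emph{truncation} is $F^{(j-1)}:=F_0$. We say that $F$ \emph{descends to level $i$} if this can be repeated down to $F^{(i)}$. It is \emph{finite} if it descends to level $0$, and a \emph{unit} if moreover $F^{(0)}(0)\neq0$. It is \emph{normal} if it is $e^\gamma$ times a unit, and \emph{linear} if it is $\gamma$ plus a finite element, for some form $\gamma$.

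By the two-constants theorem the expansions hold on the tubes. By Cauchy's estimates they can be differentiated, and derivatives commute with truncations.

On $D:=D_m$ we have $1\ll|X_1|\ll\dots\ll|X_m|$, and each point of $D_j$ extends to a point of $D$. The set $D$ has a basis of connected standard neighborhoods. Indeed, impose $|b|,|u|<1/K$ and, for free $j$, $K|X_{j-1}|<X_j<K^{j-n}|e^{\ell_n}|$. For large $K$ each free scale then ranges over a non-empty interval.

\subsection{Composition and restriction}

\begin{lemma}\label{comp}
Let the tuple $g\in E_m^n$ descend to level $i$. Let $\Psi$ be holomorphic and $O(e^{C|X_i|})$ on the balls of radius $e^{-C|X_i|}$ around the values of $g^{(i)}$. If all $\partial^\alpha\Psi\circ g^{(i)}$ belong to $E_i$, then $\Psi\circ g\in E_m$, with truncations $\Psi\circ g^{(j)}$. The coefficients of $\Psi\circ g^{(j)}$, for $j>i$, are polynomials in those of $g^{(j)}$ and in the $\partial^\alpha\Psi\circ g^{(j-1)}$.
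\end{lemma}
\begin{proof}
Use induction on $j$ and Taylor's formula at $g^{(j-1)}$, the increment being $j$-small.
\end{proof}

In particular, finite elements can be substituted in analytic germs. We can \emph{adjoin} to a chart a parameter, or a free scale in any position, and all old expansions remain valid. The opposite operation is \emph{restriction} to a hypersurface $y=G+\lambda$, where $y$ is a coordinate and $G\in E_m$. We allow two cases.
\begin{enumerate}[(a)]
\item $y$ is a parameter, $\lambda=0$, $G$ is finite, and $G^{(0)}$ and $\partial_yG^{(0)}$ vanish at the origin.
\item $y=X_i$ is free, $\lambda$ is a form in the lower free scales, and $G>0$ is $e^\ell$ times a unit. The form $\ell$ is positive, has level $<i$, and fits at place $i$ in the increasing sequence of the $\ell_j$.
\end{enumerate}
If $y$ is a real coordinate, $G$ must be real on $D$.

\begin{lemma}\label{restr}
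The coordinates other than $y$ carry a chart, and solving for $y$ gives a bijection $\iota$ from its domain $D'$ onto $D\cap\{y=G+\lambda\}$. Let $\iota^{(j)}$ be the map given by $y=G^{(j)}+\lambda$. The new dependent scales are $X_j'=X_j\circ\iota^{(j-1)}$ and, in case (b), $X'_i=G^{(i-1)}$. If $F\in E_j$ then $F\circ\iota^{(j)}\in E'_j$, and these maps commute with truncations.
\end{lemma}
\begin{proof}
We construct the solutions $y=\varphi^{(j)}$ inductively. In case (a), $\varphi^{(0)}$ is given by the implicit function theorem. In case (b) nothing changes below level $i$, and $\varphi^{(i-1)}=G^{(i-1)}+\lambda$.

Suppose $\varphi^{(j-1)}$ is known, and let $q'\in D'_j$. If $y$ is real, give it the value $\Re\varphi^{(j-1)}(q')$. This yields a point of $D_j$, which extends to a point of $D$. There $G$ is real and $G-G^{(j-1)}$ is $j$-small. Since $\partial_yG^{(j-1)}$ is infinitesimal, $\Im\varphi^{(j-1)}(q')$ is $j$-small. Hence $\iota^{(j-1)}(q')$ lies in the $j$-tube, and $\Im X'_j=O(1)$. For complex $y$ these two facts are obvious.

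The map $y\mapsto G^{(j)}+\lambda$ has infinitesimal derivative and moves $\varphi^{(j-1)}$ by a $j$-small amount. So it has a unique fixed point $\varphi^{(j)}$ at $j$-small distance. We find its expansion term by term from Taylor's formula. The only divisor is the unit $1-\partial_yG^{(j-1)}\circ\iota^{(j-1)}$. The difference $X_j\circ\iota^{(j)}-X'_j$ is $j$-small (after subtracting $\lambda$ if $y=X_j$), so Taylor's formula also expands $F\circ\iota^{(j)}$.

The argument for $\Im\varphi^{(j-1)}$ shows that $\varphi^{(m)}$ is real when $y$ is. Conversely, at a point of the hypersurface, $y-\varphi^{(j-1)}$ is $j$-small by induction on $j$. Hence $y=\varphi^{(m)}$ there.
\end{proof}

\section{Quasianalyticity}

\subsection{A Phragm\'en--Lindel\"of lemma}
Let $f$ be a bounded smooth function on $\{\Re Z\geq0,\ |Z|\geq R\}$ with $|\db f|\leq e^{-\omega(|Z|)|Z|}$, where $\omega$ is non-decreasing and tends to $\infty$. Say that $f$ has \emph{decay $a$} if it is $O(e^{-a\Re Z})$ along some curve on which $Z\to\infty$ and $\arg Z\to0$. Say that $f$ is \emph{rapid} if it has every decay $a>0$.

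\begin{lemma}\label{PL}
\begin{enumerate}[(i)]
\item If $f$ has decay $a$, then $f=O(e^{-a\Re Z})$ everywhere.
\item If $f$ is rapid, then $f=O(\exp(-\frac12\omega(|Z|/2)\Re Z))$. If $f$ is also holomorphic, then $f=0$.
\item If $f(iy)=O(e^{-\theta(y)y})$ as $y\to+\infty$, where $0\leq\theta\leq1$ and $\int^\infty\theta\,dy/y=\infty$, then $f$ is rapid.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $r$ with $\omega(r)\geq a+1$, and let $v$ be the Cauchy transform of $e^{aZ}\db f$ over $|Z|\geq r$. Then $v$ is bounded by an absolute constant, and $f-e^{-aZ}v$ is holomorphic for $|Z|>r$, bounded, and has decay $a$. The map $Z-r^2/Z$ sends this region onto the half-plane. The classical Phragm\'en--Lindel\"of theorem gives
\[
|f|\leq C\exp\bigl(-a\Re(Z-r^2/Z)\bigr),
\]
with $C$ independent of $a$ and $r$. This proves (i). For (ii) take $r=|Z|/2$ and $a=\omega(r)-1$. If $f$ is holomorphic, let $a\to\infty$.

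For (iii), fix $a$. Given a large $y_0$, choose $y_1$ with $\int_{y_0}^{y_1}\theta\,dy/y=a$. Let $P$ be holomorphic with real part the Poisson integral of $\theta(y)y\,\mathbf 1_{[y_0,y_1]}$. Then $0\leq\Re P\leq(2+2a)|Z|$. The function $fe^P$ is bounded, its boundary values are at most $C_a$, and $|\db(fe^P)|\leq C_ae^{-|Z|}$, with $C_a$ independent of $y_0$. Subtracting a Cauchy transform and using the maximum principle, we get $|fe^P|\leq C'_a$. As $y_0\to\infty$ we have $\Re P(x)\to ax/\pi$ for real $x$. So $f$ has decay $a/\pi$.
\end{proof}

\subsection{Lines}
Consider a chart without real parameters whose only free scale is the first. Write its scales as $Y_1=t,Y_2,\dots,Y_m$, and put $L_j=\log Y_j$ and $M_j=|e^{\ell_{j+1}}|$. Let $\Omega_j=\Omega_j(K)$ be the germ at infinity of the component containing the real ray of
\[
\{t\in\Omega_{j-1}(K):\ |\Im(L_j-K/\log t)|<\pi/2\},\qquad \Omega_0=\mathbb C\setminus(-\infty,0].
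\]
The constant $K$ may always be increased. Put $d(W)=\Re W+2\max(\Im W,0)$.

A \emph{tower} for $f\in E_j$ is a list of smooth \emph{pieces} $f_i$ on $\Omega_i$, for $j\leq i\leq m$, holomorphic in $u$ near $0$, such that $f_m=f$ and:
\begin{enumerate}[(T1)]
\item $f_i=O(e^{C\Re Y_i})$;
\item $f_m$ is holomorphic, and for $i<m$ the function $\db f_i$ and each of its derivatives are $O(e^{-cM_i})$;
\item $f_i-f_{i-1}=O(e^{-c\,d(Y_i)})$ on $\Omega_i$, for $i>j$.
\end{enumerate}
Let $H_j$ be the set of elements of $E_j$ all of whose nodes have towers, and let $H=H_m$. The chart is a \emph{line} if $\beta_j\in H_{j-1}$ for all $j$. In the definitions above, $L_j$ and $M_{j-1}$ are computed on $\Omega_{j-1}$ from the pieces of index $j-1$ of the $\beta_i$, so there is no circularity. The asymmetry of (T3) between the upper and lower half-planes is essential.

\begin{lemma}\label{geom}
On $\Omega_j(K)$ the following hold as $t\to\infty$.
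\begin{enumerate}[(a)]
\item $Z_j=Y_je^{-K/\log t}$ is a diffeomorphism onto the germ of the right half-plane, and $\log|Z_j'|=O(\log|Y_j|)$. Given $\eps>0$, we have $\Re Z_j\geq(1-\eps)\Re Y_j$ on $\Omega_j(K')$ for large $K'$.
\item $\Re Y_j\geq|Y_j|^{1-o(1)}$, $\Re Y_{j-1}=o(\Re Y_j)$ and $|Y_j|=o(M_j)$.
\item If $f\in H_j$ has only positive exponents, $f_j$ and its derivatives are $O(e^{-c\Re Y_j})$. If $f\in H_j$ is finite, $f_j-f^{(0)}$ and its derivatives are $O(e^{-c\Re t})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=1$, (a) and (b) are immediate. Let $j>1$. We work with pieces of index $j-1$, whose antiholomorphic derivatives are negligible in what follows.

Put $g_i=L_i'$, and let $\kappa(i)$ be the level of $\ell_i$. By (b) and (c) on $\Omega_{j-1}$ and induction on $i$, we have $Y'_{i-1}=o(Y_i')$ and $g_i\sim cY_{\kappa(i)}g_{\kappa(i)}$. Hence $g_j$ is asymptotic to a positive constant times a product of scales $Y_l$ with $l\leq\kappa(j)$, and $g_l=o(g_j)$ for these $l$. The function $g_j-g_{j-1}$ has the same shape, because $\ell_j-\ell_{j-1}$ is positive (for $j=2$, because $g_1=1/t$).

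Start at a large real $t$ and follow the arc on which $|Z_j|$ is constant, parametrized by $\theta=\arg Z_j$. While it stays in $\Omega_{j-1}$ we have $dL_l\sim i(g_l/g_j)\,d\theta$. So the $Y_l$ with $l\leq\kappa(j)$ vary by factors $1+o(1)$. Therefore $g_j$, $g_{j-1}$, $g_j-g_{j-1}$ and $-(1/\log t)'$ remain asymptotic to fixed positive numbers along the arc. It follows that $\arg Z_{j-1}$ and $\theta-\arg Z_{j-1}$ both increase with $\theta$, the latter at a rate at least $(\log|Y_j|)^{-C}$. Their initial values are $O(1/|Y_{j-1}|)$. Moreover, either $g_{j-1}=o(g_j)$ or $|Y_{j-1}|\geq|Y_j|^c$. In both cases the arc reaches $\theta=\pm\pi/2$ without leaving $\Omega_{j-1}$. These arcs fill $\Omega_j$ and give the diffeomorphism.

Where $|\theta|\geq\pi/4$, the number $\delta=|\Im(1/\log t)|$ is at least $(\log|Y_j|)^{-C}$, and $|\arg Y_j|=|\theta|-K\delta$. This gives the rest of (a), and $\Re Y_j\geq c\,\delta|Y_j|$. The ratio $r=Y_{j-1}/Y_j$ has $r'=O(e^{-c\Re t})$, so $\Im r=o(\delta)$ there. Thus
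\[
\Re Y_{j-1}\leq|r|\Re Y_j+|\Im r|\,|Y_j|=o(\Re Y_j).
\]
The real part of a form is therefore governed by its last term, whence $|Y_j|=o(M_j)$.

From now on we compute $Z_j$ with pieces of index $j$. By (T3) this changes it, and its derivative, by $O(e^{-c\Re Y_j})$. Lemma~\ref{PL}(i) now applies to $f_je^{-CY_j}$ in the variable $Z_j$, and with (a) it gives the first bound in (c). Derivatives are estimated by the Cauchy--Pompeiu formula on unit discs of the $Z_j$-plane. The second bound follows by applying the first, and (T3), to the successive truncations.
\end{proof}

By (c), identities between elements of $H_j$ hold between their pieces up to exponentially small errors. In particular $M_j\asymp|Y_{j+1}|$.

\begin{proposition}\label{QA1}
If $f\in H_j$ is $O(e^{-N|Y_j|})$ for every $N$, then $f=0$.
\end{proposition}
\begin{proof}
Differentiating at $u=0$, we may assume that there are no parameters. As in Lemma~\ref{geom}(c), $f_j$ is bounded on $\Omega_j$, and it is rapid in the variable $Z_j$. We show that if $f_i$ is rapid in $Z_i$, then $f_{i+1}$ is rapid in $Z_{i+1}$. Then $f=f_m=0$ by Lemma~\ref{PL}(ii). On the upper boundary of $\Omega_{i+1}$ we have $f_{i+1}-f_i=O(e^{-c|Y_{i+1}|})$. So it suffices to prove there, for $f_i$, the bound required in Lemma~\ref{PL}(iii).

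Suppose first that $i\ge2$ and $\kappa(i+1)=\kappa(i)$. Let $\rho=\log(Y_{i+1}/Y_i)$. As in the last proof, $\rho'/g_i$ is bounded and asymptotically positive. So $\Re\rho$ increases along the real ray, and it changes by $O(1)$ along the arcs of $\Omega_i$ and when $|Z_i|$ is halved. Lemma~\ref{PL}(ii) gives
\[
f_i=O\bigl(\exp(-c|Y_{i+1}|\cos\arg Z_i)\bigr).
\]
On the upper boundary $Z_{i+1}=iy$ we have $\cos\arg Z_i\asymp\Im\rho$. Integrate $\rho\,dZ_{i+1}/Z_{i+1}$ around a quarter annulus. On the real ray $\Im\rho=O(|Y_{i+1}|^{-c})$. Hence $\int\Im\rho\,dy/y$ differs by $O(1)$ from the integral of $\Re\rho\,d\theta$ over the outer arc, which tends to infinity. This is the required bound.

Otherwise let $\kappa=\kappa(i+1)$. Then $\log M_i\asymp\Re Y_\kappa\gg\log|Y_i|$ on $\Omega_i$. We apply Lemma~\ref{PL}(ii) three times. First, $f_i=O(e^{-c|Y_i|^3})$ on the real ray. So $f_i$ is rapid in the variable $Z_i^2$ on the sector $|\arg Z_i|\leq\pi/4$. In this sector $|\arg Y_\kappa|\leq\pi/4+o(1)$, and $|Y_\kappa|$ changes by a bounded factor along arcs and when $|Z_i|$ is halved. The second application gives $f_i=O(\exp(-|Y_{i+1}|^{2\eps}))$ on the real ray, for some small $\eps>0$. Finally $g_i=o(g_{i+1})$, so the argument with arcs shows that $Y_{i+1}^\eps$ maps a part of $\Omega_i$ onto the half-plane. In this variable $f_i$ is rapid, and we obtain $f_i=O(e^{-c|Y_{i+1}|})$ on $\Omega_{i+1}$.
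\end{proof}

So expansions in $H_j$ are unique. Taking the first non-zero coefficient at each level, we see that a non-zero element is $e^\gamma f$ with $f$ finite and $f^{(0)}\neq0$. In particular an element with finite values is finite.

\begin{lemma}\label{Hclosed}
\begin{enumerate}[(a)]
\item $H_j$ is an algebra containing the $e^\gamma$ with $\gamma$ of level $\leq j$. It is stable under $\partial_u$, under substitution of finite elements in analytic germs, and under restriction in a parameter.
\item If $f\in H$ differs by $O(1)$ from a real function of $t$, then $f$ becomes linear after the line is enlarged by at most one scale, which is $O(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), perform each operation on the pieces. By Lemma~\ref{geom}(c) the pieces of a finite element converge to its truncation at level $0$. So the substitutions are defined and the fixed point problems are contractions. The bounds (T1)--(T3) are preserved by Lemma~\ref{geom}(b).

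For (b) we may put $u=0$. If $f$ is not finite, it is normal. If $f\asymp Y_i$, the limit of $f/Y_i$ is real, and we subtract that multiple of $Y_i$. After finitely many steps the remainder is finite, or it is $\pm R$ with $Y_{i-1}\ll R\ll Y_i$ for some $i\le m+1$ (read $Y_{m+1}=\infty$). In the second case insert $R^{(i-1)}$ as a new scale. In each tower that has a piece of index $i-1$, repeat that piece. The conditions (T1)--(T3) still hold.
\end{proof}

If $Y$ is a positive function of $t$, we write $f\in\HH(Y)$ to mean that, after enlarging the line, $f\in H_n$ for some $n$ with $Y_n=O(Y)$.

\subsection{Tame functions}
Consider a chart without complex parameters. A \emph{test curve} of level $j$ and precision $N$ is a tuple $\psi$ of elements of $H$, on some line, such that
\[
\psi-\psi_0=O(e^{-N|X_j(\psi_0)|})
\]
for some map $\psi_0(t)$ with values in $D_j$ for infinite $t$.

Put $A_0=E_0$. An element $F\in E_j$ is \emph{tame}, written $F\in A_j$, if its coefficients lie in $A_{j-1}$ and the following holds for some $N$. Whenever $\psi$ is a test curve of level $j$ and precision $N$, with components in $\HH(Y)$ and with $X_j(\psi_0)=O(Y)$, we have $F\circ\psi\in\HH(Y)$.

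Put $A=A_m$. The chart is \emph{real} if all $\beta_j$ are tame and each dependent $X_j$ is the truncation of some $\wt X_j\in A$ which is real on $D$. For free scales put $\wt X_j=X_j$.

\begin{lemma}\label{Aclosed}
On a real chart, $A_j$ is an algebra containing the $e^\gamma$ with $\gamma$ of level $\leq j$. It is stable under derivatives and under substitution of finite elements in analytic germs. Adjunction of real coordinates, and restriction with $G\in A$, produce real charts and preserve tameness.
\end{lemma}
\begin{proof}
Use induction on $j$. Sums, products, exponentials and substitutions are covered by Lemma~\ref{Hclosed}. For derivatives, use the test curve $\psi+e^{-NX_j\circ\psi}u'$, with new complex parameters $u'$, and differentiate in $u'$. Adjunction is clear.

For restriction, let $\psi'$ be a test curve of level $j$ for the new chart, with components in $\HH(Y)$. Let $\varphi_*$ be a long partial sum of the expansion of $\varphi^{(j)}$. Its coefficients are tame by induction (apart from the summand $\lambda$, which is a combination of coordinates). Complete $\psi'$ by
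\[
y=\varphi_*\circ\psi'+e^{-NX'_j\circ\psi'}u'.
\]
If $\psi'$ and $\varphi_*$ are precise enough, this is a test curve of precision $N$ for the old chart. The equation $y=G^{(j)}+\lambda$ becomes $u'=G_1$, with $G_1\in\HH(Y)$ infinitesimal. We solve it by Lemma~\ref{Hclosed}(a). Hence $\iota^{(j)}\circ\psi'$ is a test curve of precision $N$ with components in $\HH(Y)$, and the assertion follows.
\end{proof}

\begin{proposition}\label{QA}
On a real chart, an element of $A_j$ which is $O(e^{-N|X_j|})$ for every $N$ is zero. Hence every non-zero $F\in A$ is $e^\gamma f$, with $f$ finite and $f^{(0)}\ne0$.
\end{proposition}
\begin{proof}
Restrict successively, for each free $i>1$, to $X_i=\wt X_{i-1}e^{\eps X_1}$ with $\eps>0$ small (to $X_2=e^{\eps X_1}$ if $i=2$). On the resulting chart, $b=0$, $X_1=e^t$ is a test curve of every precision. By the last proof it gives a test curve $\psi$ of level $j$ and of every precision for the original chart, with components in $\HH(|X_j(\psi_0)|)$. For large $N$, Proposition~\ref{QA1} applies to the composite of the given function with $\psi+e^{-NX_j\circ\psi}u$. So the function vanishes near $\psi_0(t)$ for all large $t$. It is analytic on a connected neighborhood of $D$, so it is zero.
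\end{proof}

We call $\gamma$ and $f^{(0)}$ the \emph{leading form} and \emph{leading coefficient} of $F$. They are characterized by the estimate $F=e^\gamma(f^{(0)}+O(e^{-cX_1}))$ on $D$.

\section{Monomialization}

Fix a real chart and a point $q_*\in D$. From now on forms are evaluated on the real scales $\wt X_j$. A \emph{refinement} is obtained by finitely many adjunctions, restrictions and analytic changes of parameters, and comes with a point over $q_*$. Normal and linear elements remain so under refinement.

By subtracting multiples of the scales one can write any number in ${}^*\R$ as
\begin{equation}\label{decomp}
\gamma(q_*)+c+y,\qquad \gamma\text{ a form},\quad c\in\R,
\end{equation}
where $y$ is either infinitesimal, or infinite and not of the size of any scale. Accordingly $y$ can be adjoined as a parameter, or $|y|$ as a free scale.

\subsection{An invariant of analytic germs}
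Let $f_0\neq0$ be a real analytic germ in $k$ variables with $f_0(0)=0$. Take coordinates $x_1,\dots,x_k$ and weights $w_1\geq\dots\geq w_i\geq0$. The weights are \emph{admissible} if $f_0$ has weighted order at least $1$ when $x_l$ has weight $w_{\min(l,i)}$. A vector field has \emph{type $l$} if it annihilates $x_1,\dots,x_{l-1}$. For $l\leq i$ it lowers the weighted order by at most $w_l$, and we assign it the weight $w_l$.

A \emph{presentation of length $i$} consists of coordinates and positive admissible weights such that, for each $n\leq i$,
\[
x_n=\Delta_nf_0,
\]
where $\Delta_n$ is a product of analytic vector fields of types $\leq n$ and of total weight $1-w_n$. It is \emph{complete} if $(w_1,\dots,w_i,0)$ is admissible too.

An incomplete presentation of length $i-1$ can be extended, with $w_i$ the least admissible weight. Indeed, $f_0$ then has a monomial $x^\alpha$ of weight $1$ involving some $x_l$ with $l\geq i$. The function $\partial^{\alpha-e_l}f_0$ has weighted order at least $w_i$ and non-zero derivative in $x_l$ at the origin. We use it as the $i$-th coordinate, dropping $x_l$.

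Given the previous weights, the condition on total weight confines $1/w_n$ to a discrete set. So the $k$-tuples $(1/w_1,\dots,1/w_r,\infty,\dots,\infty)$ of complete presentations are well ordered lexicographically. Let $\operatorname{inv}(f_0)$ be the least one that occurs for $f_0$.

\subsection{Refinements}

\begin{proposition}\label{mono}
Every real $F\in A$ is zero or normal on some refinement. This refinement either has fewer parameters, or has as many parameters and the same real scales.
\end{proposition}
\begin{proof}
Let $F=e^\gamma f$ as in Proposition~\ref{QA}, and suppose that $f_0=f^{(0)}$ vanishes at $0$. We use induction on the number of parameters, and then on $\operatorname{inv}(f_0)$.

Take a presentation of length $r$ that realizes the invariant, and use its coordinates as parameters. For $n=1,\dots,r$ in turn, read $\Delta_n$ in the current parameters and replace $x_n$ by $\Delta_nf$. This is an adjunction followed by a restriction, and it is the identity at level $0$. We now have $x_n=\Delta_nf$ exactly. The vector fields involved have finite coefficients, and those of type $l$ annihilate $x_1,\dots,x_{l-1}$. Write $x=(x_1,\dots,x_r)$, and $y$ for the other parameters.

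If some $x_n(q_*)=0$, restrict to $x_n=0$. If the decomposition \eqref{decomp} of some $\log|x_n(q_*)|$ gives a new scale, adjoin it and eliminate $x_n$. In both cases the number of parameters drops. So assume $x_n(q_*)\asymp e^{-\gamma_n(q_*)}$ with positive forms $\gamma_n$.

For $w\cdot\alpha<1$, let $-\gamma_\alpha$ be the leading form of the restriction of $\partial_x^\alpha f$ to $x=0$, if this restriction is not zero. The presentation is complete, so $\gamma_\alpha>0$. Let $\mu>0$ be the least of the forms $\gamma_n/w_n$ and $\gamma_\alpha/(1-w\cdot\alpha)$, and let $j$ be its level. Adjoin parameters $x'_n$ and restrict to
\[
x_n=e^{-w_n\mu}(c_n+x'_n),
\]
where $c_n\in\R$ is chosen so that $x'_n(q_*)$ is infinitesimal. Now $x$ is $j$-small. So Taylor's formula for $f^{(j)}$ at $x=0$ applies, and $X_1,\dots,X_j$ change by $j$-small amounts between $0$ and $x$. It shows that $f'=e^\mu f$ is finite, with leading coefficient
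\[
g=\sum_{w\cdot\alpha\leq1}g_\alpha(y)(c+x')^\alpha .
\]
The terms with $w\cdot\alpha=1$ are those of $f_0$. By the choice of $\mu$, either $c\neq0$, or $g_\alpha\neq0$ for some $\alpha$ with $w\cdot\alpha<1$.

If $V$ is one of our vector fields of type $l$, put $V'=e^{-w_l\mu}V$. Since $V\mu$ is $O(e^{C|X_{j-1}|})$, the function $V'\mu$ is $j$-small. Hence
\[
V'x'_n=e^{(w_n-w_l)\mu}Vx_n+(j\text{-small}).
\]
So $V'$ has finite coefficients, and its truncation at level $0$ has type $l$ in the coordinates $(x',y)$. For the same reason $\Delta_nf=x_n$ gives $\Delta'_ng=c_n+x'_n$, where $\Delta'_n$ is the product of these truncations.

If $g(0)\neq0$ we are done. Otherwise put $w_{r+1}=0$, and let $i$ be the least index such that $(w_1,\dots,w_i)$ is not admissible for $g$. If $(w_1,\dots,w_n)$ is admissible and $n\le r$, then $c_n=\Delta_n'g(0)=0$. So $i$ exists, by the choice of $\mu$, and $g$ has a presentation of length $i-1$ with weights $w_1,\dots,w_{i-1}$. It extends with an $i$-th weight larger than $w_i$. Thus $\operatorname{inv}(g)<\operatorname{inv}(f_0)$.
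\end{proof}

\begin{corollary}\label{explog}
Let $F\in A$ be real. After a refinement:
\begin{enumerate}[(a)]
\item $F=0$ if $F(q_*)=0$, and $1/F\in A$ otherwise;
\item any given number in ${}^*\R$ is the value at $q_*$ of a real element of $A$;
\item $F$ is linear, and so $e^F\in A$;
\item $\log F\in A$ if $F(q_*)>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) follows from Proposition~\ref{mono}. For (b), apply \eqref{decomp} to the logarithm of the absolute value.

For (c) use induction on the number of parameters, and then on the number of scales that are $O(F)$ at $q_*$. By Proposition~\ref{mono} we may assume that $F$ is normal, positive and infinite. If $F\asymp X_i$ at $q_*$ with $X_i$ dependent, subtract a multiple of $\wt X_i$ and use the induction hypothesis. Otherwise, adjoining a scale if necessary, $cF/X_i$ is infinitely close to $1$ at $q_*$ for a free $X_i$ and some $c>0$. Decompose $X_i-cF$ at $q_*$ as in \eqref{decomp}, adjoin $y$, and restrict to $X_i=cF+\gamma+c'+y$. This is a restriction of type (b), in which $\lambda$ collects the free scales. After it $F$ is linear.

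For (d), take $s\in A$ with $s(q_*)=\log F(q_*)$, and apply (c) to $s$ and (a) to $e^s-F$.
\end{proof}

\section{Analysis of saddles and saddle-nodes}

\subsection{Passage maps}\label{models}
We consider two analytic models. The first is
\begin{equation}\tag{I}
\dot x=B_-(z)x+O(|x|(|x|+|y|)),\quad \dot y=B_+(z)y+O(|y|(|x|+|y|)),\quad \dot z=O(|x||y|).
\end{equation}
The eigenvalues $\lambda_i$ of $B_-$ and $B_+$ are real, negative and positive respectively. Either $x,y,z$ are scalars (a \emph{curve of saddles}), or $z$ is absent and $(x,y)\in\R^3$ (a \emph{saddle}).

The second model, a \emph{prepared saddle-node}, is
\begin{equation}\tag{II}
\frac{dv_i}{dw}=\lambda_i(z)v_i+z^{M}F_i(z,v),\qquad i=1,2,\quad w=z^{-k},\quad M=2k+2 .
\end{equation}
Here $k\ge1$, the $\lambda_i$ are real polynomials with $\lambda_i(0)\neq0$, and $F$ is real and holomorphic near $\{z=0,\ |v|\leq4\}$. If $\lambda_1(0)=\lambda_2(0)$ we require one of the following:
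\begin{itemize}
\item $v_2$ divides $F_2$;
\item $F(z,0)=0$, and the linearization along $v=0$ has a formal invariant line $v_2=p(z)v_1$ with $p\in\R[[z]]$.
\end{itemize}
We use $w$ as time, and split $v$ into its contracting components $x$ and its expanding components $y$. One of the two groups may be empty.

Following Shilnikov \cite{Shi}, we prescribe a duration $T$ and the \emph{data} $x_0=x(0)$, $y_1=y(T)$, $z_0=z(0)$. The \emph{passage map} is
\[
\Psi(T,x_0,y_1,z_0)=(y(0),x(T),z(T)).
\]
Its domain is $T>0$ together with $|x_0|,|y_1|,|z_0|<\delta$ in (I), and with $|x_0|,|y_1|<1$, $0<z_0<\delta$ in (II). We use maximum norms, and $\delta$ is small. Write $z_1=z(T)$ and $w_0=z_0^{-k}$.

\begin{lemma}\label{ext}
Let the data range over a complex neighborhood of their closed domain. Then $\Psi$ is holomorphic near every real $T\geq0$. For small $\eta>0$ and large $R$ it extends, holomorphic and bounded, to the large $T$ with $\Re T>|T|^{1-\eta}$, provided that
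\[
|\Im\lambda_i(z_0)\,\Im T|<\eta\Re T\ \text{ in (I)},\qquad |w_0|>3|T|\ \text{ or }\ \Re w_0>R\ \text{ in (II)}.
\]
\end{lemma}
\begin{proof}
Join $0$ to $T$ by the broken line with vertices $\frac13\Re T$ and $T-\frac13\Re T$. Along it, $\Re(\lambda_i\,dt)$ has the sign of $\lambda_i(0)$ and is comparable to $\Re dt$. In (II) this is because $|z|=O((\Re T)^{-1/k})$ on the middle segment. Write the problem as a system of integral equations, integrating $x$ and $z$ from $0$ and $y$ from $T$.

In (II) the integral $\int|z|^M|dw|$ is small, so the system is a contraction. In (I) it is a contraction on the functions with $|x|\leq C\delta e^{-c\Re t}$, $|y|\leq C\delta e^{-c\Re(T-t)}$ and $|z-z_0|\leq\delta e^{-c\Re T/2}$. Indeed the nonlinear terms are exponentially small on the middle segment, which absorbs its length and the powers of $|T|$ due to Jordan blocks. The same contractions work near any finite real $T$.
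\end{proof}

\subsection{Lateral functions}
For small $\eta>0$ let $S_0=\{0<|z|<\eta\}$, and for $n\geq1$ let
\[
S_n=\{z\in S_0:\ -\pi/2<\arg z^{-n}<\pi/2+\eta,\ \ d(z^{-n})>|z|^{-n(1-\eta)}\},
\]
with the argument continued from $z>0$. A function $h$ is \emph{lateral}, with \emph{orders} $0=n_0<\dots<n_s$, if for some $\eta$ there are bounded smooth functions $h_i$ on $S_{n_i}$ such that:
\begin{itemize}
\item $h=h_s$ is holomorphic;
\item for $i<s$, $\db h_i$ and each of its derivatives are $O(\exp(-c|z|^{-n_{i+1}}))$;
\item $h_i-h_{i-1}=O(\exp(-c\,d(z^{-n_i})))$ on $S_{n_i}$.
\end{itemize}
We allow holomorphic dependence on further variables. The function $h_0$ is smooth at $0$, so $h$ has an asymptotic power series in $z$. Lateral functions are stable under derivatives, analytic operations, implicit functions in the further variables, and division by $z$ when they vanish at $0$.

\begin{lemma}\label{integ}
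Let $Q$ be a real polynomial in $1/z$ of degree $l<k$, plus a real multiple of $\log z$. Let $f$ be lateral, with orders among $0,l,k$ if $l>0$. Then $e^Qf\,z^{-l-1}dz$ has a primitive $e^Qh+c\log z$, where $h$ is lateral with the orders of $f$ and $l$. The constant $c$ is zero unless $e^{-Q}$ is holomorphic at $0$.
\end{lemma}
\begin{proof}
Solving formally up to a finite order, we may assume that $f$ vanishes to high order at $0$. If $l=0$, integrate each $f_i$ radially from $0$.

Let $l>0$ and $W=z^{-l}$. We look for $h=e^{-Q}\int e^Qf\,dW$, and we may assume that $f$ has orders $0,l,k$. For $h_0$, integrate $f_0$ over the horizontal segment of length $|W|/2$ that ends at $W$ and along which $\Re Q$ increases. For $h_1$, integrate $f_1$ from infinity along a ray on which $e^Q$ decays (of argument $0$ or $\pi/2+\eta/2$), and then along the circle of radius $|W|$. Both have the required $\db$-bounds, since $|Q|=O(|W|)$.

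To see that $h_1$ is bounded, replace its path by one along which $\Re Q$ increases. This is a ray ending at $W$, except when $\Re Q$ increases to the right and $\Im W<0$. In that case use an arc of the lower boundary of $S_l$ followed by a horizontal segment. By Green's formula the replacement changes $h_1$ by $O(1)$.

The bounded function $h_1-h_0$ solves the homogeneous equation up to $O(e^{-c\,d(W)})$. Integrating over a horizontal segment of length comparable to $d(W)$, we get $h_1-h_0=O(e^{-c\,d(W)})$ after decreasing $\eta$. Finally, the closed form $e^Qf_2\,dW-d(e^Qh_1)$ is $O(\exp(-c\,d(z^{-k})))$ on $S_k$. Its radial integral from $z=0$ defines $e^Q(h_2-h_1)$.
\end{proof}

In model (II), attach to the monomial $\nu^\alpha e_i$ the function $\mu=\langle\alpha,\lambda\rangle-\lambda_i$. The monomial is \emph{resonant} if $\mu(0)=0$. Let $I$ be the ideal generated by $(\nu_1\nu_2)^N$ if $\lambda_1(0)\lambda_2(0)<0$, and let $I=0$ otherwise.

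\begin{lemma}\label{NF}
There is a lateral $h(z,\nu)$ with orders $0,k$, small on $|\nu|\leq2$, such that $v=\nu+h$ transforms (II) into
\[
d\nu/dw=\operatorname{diag}(\lambda_i)\,\nu+z^Mg(z,\nu)\pmod I,
\]
where $g$ is a finite sum of resonant monomials with lateral coefficients.
\end{lemma}
\begin{proof}
Outside $I$ there are finitely many resonant monomials, and the others satisfy $|\mu(0)|\geq c(1+|\alpha|)$. We seek $h$ without resonant terms. Then $g$ is the resonant part of $F(z,\nu+h)$, and the coefficients of $h$ must satisfy
\[
(\partial_w+\mu)h_{\alpha,i}=z^M\bigl(F(z,\nu+h)-D_\nu h\cdot g\bigr)_{\alpha,i}.
\]
Let $\Sigma=\{\Im w>R-|\Re w|^{1+\eta}\}$, with $\eta<1/k$ and $R$ large. Each point of $\Sigma$ is joined inside $\Sigma$ to $\Re w=+\infty$ and to $\Re w=-\infty$ by paths on which $\Re w$ is monotone and $|dw|\leq C|w|^\eta|d\Re w|$. Since $\mu=\mu(0)(1+O(z))$ uniformly, integration along one of these paths inverts $\partial_w+\mu$. Applied to $z^M$ times a bounded holomorphic function, this inverse has norm $o(1)/(1+|\alpha|)$ as $R\to\infty$. So the system is a contraction for the norm $\sum(1+|\alpha|)2^{|\alpha|}\sup_\Sigma|h_{\alpha,i}|$.

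The same holds on $-\Sigma$. We get solutions on $2k$ regions covering a punctured disc of the $z$-plane. If two of them are defined on a horizontal segment of length $2s$, their difference at the midpoint is $O(e^{-cs})$. This follows from the same estimate on the segment, with the weight $\exp(-c\cdot\text{distance to the ends})$. Take for $h_1$ the solution on the principal lift of $\Sigma$. For $h_0$, glue all the solutions by a partition of unity in $\arg z$, in narrow sectors around the directions where $w$ is real.
\end{proof}

If $\lambda_1(0)=\lambda_2(0)$, this normal form is linear, and we may take it triangular. Indeed, if $v_2$ divides $F_2$, then $\nu_2$ divides the second components of $h$ and $g$. Otherwise $F(z,0)=0$, and the normal form is the analytic linearization along $v=0$. The slope of an invariant line satisfies a Riccati equation $dp/dw=(\lambda_2-\lambda_1)p+O(z^M)$. If $\lambda_2-\lambda_1=O(z^k)$, this equation is regular singular and the given formal solution converges. If $\lambda_2-\lambda_1$ has order $k-l$ with $l>0$, the proof above, in the variable $z^{-l}$, gives a lateral solution with orders $0,l$.

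\subsection{Expansion of the passage maps}
Fix real \emph{limit data} in the closed domain, and let $z_*$ be the limit of $z_0$. Put $\Lambda_i=T\lambda_i(z_0)$ in (I), and $\Lambda_i=\int_{w_0}^{w_0+T}\lambda_i\,dw$ in (II). When there are two functions $\lambda_i(z)$, let $\omega=p\lambda_1+q\lambda_2$, where $(p,q)$ generates the integer relations between their values at $z_*$ in (I), or at $0$ in (II). For a saddle put $\omega=0$.

\begin{lemma}\label{approx}
For each $N$ there is a function $\Psi_N$ such that $\Psi-\Psi_N$ and its derivatives of order $\leq N$ are $O(e^{-N\Re T})$. This holds for large $T$ with small argument and data near the limit data, with $\arg z_0$ small in (II). The function $\Psi_N$ and its derivatives are built from
\[
\text{the data},\ T,\ e^{\pm\Lambda_i},\quad\text{and}\quad 1/\omega(z_0)\ \text{ in (I)},\quad z_0^{-1},\ z_1^{\pm1},\ \log(z_0/z_1)\ \text{ in (II)},
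\]
by finitely many sums, products, and substitutions of bounded quantities in analytic germs and in lateral functions $h(z_0,\cdot)$, $h(z_1,\cdot)$ of orders at most $k$. Where $\omega(z_0)=0$ in (I), or $z_0=0$ in (II), they have expressions of the same kind without the inverses and the logarithm.
\end{lemma}
\begin{proof}
Take $N'$ much larger than $N$. In (II) use the normal form above for $N'$. In (I) use an analytic Poincar\'e--Dulac normal form at $(0,0,z_*)$ modulo $(x)^{N'}(y)^{N'}$, changing $z$ only by $O(|x||y|)$. It exists because, outside this ideal, the divisors grow linearly with the degree. If the limit data are outside the domain of the normal coordinates, extend these along the flow for a bounded time. This introduces only analytic germs.

In normal coordinates the solution satisfies $x=O(e^{-c\Re t})$ and $y=O(e^{-c\Re(T-t)})$. Divide each component of $x$ by $\exp\int_0^t\lambda_i$, and each component of $y$ by $\exp\int_T^t\lambda_i$, with $\lambda_i$ evaluated at $z_0$ in (I). The equations now have three kinds of terms.
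\begin{itemize}
\item Resonant terms internal to $x$ or to $y$ form a triangular system, solved by quadratures.
\item Resonant terms containing both $x$ and $y$ are $O(e^{-c\Re T})$. So is $z-z_0$ in (I).
\item The remainder is $O(e^{-(cN'-C)\Re T})$, with $c,C$ independent of $N'$.
\end{itemize}
Finitely many successive approximations therefore give the solution with the required accuracy. The result is a polynomial in the normal data whose coefficients are iterated integrals. In (I) these are integrals of polynomials times powers of $e^{\omega(z_0)t}$, and they are elementary. In (II) they are integrals against $z^Mdw$ of lateral functions times powers of $\exp\int\omega\,dw$. Lemma~\ref{integ}, with integration by parts for the logarithms, expresses them as stated.

It remains to return to the original coordinates. At the entry, the zero set of the normal $y$-coordinate is the stable or center-stable manifold, which is transverse to the $y$-direction. So $y(0)$ is an analytic or lateral function of $x_0$, $z_0$ and that coordinate. The same holds for $x(T)$ at the exit. These two normal coordinates are exponentially small functions of the normal data. The matching equations thus form a contraction with exponentially small constant, and finitely many iterations define $\Psi_N$.

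All derivatives of $\Psi$ and of these integrals are $O(e^{|T|})$, so the bounds on derivatives follow by interpolation. At $\omega(z_0)=0$, or $z_0=0$, the derivatives of the integrals are polynomials in $T$ times exponentials. This gives the last assertion.
\end{proof}

Let $\mathcal A$ be the algebra $A$ of a real chart or the algebra $H$ of a line. Let $g=(T,x_0,y_1,z_0)$ have components in $\mathcal A$, real in the first case. Suppose that the data are finite with real limit data, and that $T$ is infinite with infinitesimal argument. We call $g$ \emph{prepared} if $T$ and the $\Lambda_i$ are linear elements of $\mathcal A$, and moreover:
\begin{itemize}
\item in (I), $\omega(z_0)$ is zero or normal;
\item in (II), either $z_0=0$, or $z_0,z_1$ are normal with infinitesimal arguments, $\log(z_0/z_1)\in\mathcal A$, and $z_0^{-n},z_1^{-n}$ are linear for $1\le n\leq k$.
\end{itemize}

\begin{proposition}\label{tame}
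If $g$ is prepared, then $\partial^\alpha\Psi\circ g\in\mathcal A$ for all $\alpha$.
\end{proposition}
\begin{proof}
\emph{Expansions.} Let $h(z,\nu)$ be lateral, let $\nu$ be finite, and let $z=z_0$ or $z_1$ be infinitesimal, with leading form of level $n$. The asymptotic series of $h$ expands $h(z^{(n)},\nu^{(n)})$, and Lemma~\ref{comp} treats the higher levels. The only new nodes are derivatives of $h$ at truncations of $(z,\nu)$.

Suppose for a moment that these functions lie in $\mathcal A$. Then so do the derivatives of $\Psi_N$, evaluated at $g$. Let $j$ be the level of the form of $T$. By Lemma~\ref{approx}, the truncations $(\partial^\alpha\Psi_N\circ g)^{(j)}$ approximate $\partial^\alpha\Psi\circ g^{(j)}$ to arbitrary order. Their coefficients stabilize, by uniqueness of expansions. So $\partial^\alpha\Psi\circ g^{(j)}\in E_j$, and Lemma~\ref{comp} applies again. The only new nodes are derivatives of $\Psi$ at $g^{(i)}$ for $i\geq j$. It remains to show that the new nodes have towers, or are tame.

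\emph{Towers on a line.} On $\Omega_i$, substitute the pieces of the arguments in $h_r$, where $n_r$ is the largest order with $z^{-n_r}=O(Y_i)$. Since $z^{-n_r}$ is linear, Lemma~\ref{geom}(b) shows that the piece of $z$ takes values in $S_{n_r}$. Comparing leading forms gives $|z|^{-n_{r+1}}\geq cM_i$ on $\Omega_i$, whence (T2). When $r$ changes from $i-1$ to $i$, we have $d(z^{-n_r})\asymp d(Y_i)$, whence (T3).

For $\Psi$, substitute the pieces of $g$ in the extension of Lemma~\ref{ext}. Its hypotheses hold on $\Omega_i$ for $i\geq j$. Indeed, $T$ and $\Lambda_i$ are linear, so Lemma~\ref{geom}(b) gives $\Re T\geq|T|^{1-o(1)}$ and the condition in (I). In (II), either $w_0=O(Y_i)$ and $\Re w_0>R$, or $|w_0|\geq cM_i\gg|T|$. The derivatives of $\Psi$ at these points are bounded by powers of $|T|$. So (T1)--(T3) are inherited from $g$.

\emph{Tameness on a real chart.} Compose $g^{(i)}$ with a sufficiently precise test curve of level $i$. The quantities in the definition of a prepared tuple are real on $D$. So those that descend to level $i$ become elements of $\HH(Y)$ within $O(1)$ of real functions of $t$. If $z_0^{-1}$ does not descend, then $z_0^{(i)}=z_1^{(i)}=0$. By Lemma~\ref{Hclosed}(b), the composite tuple is prepared on an enlarged line. The case of lines shows that $\partial^\alpha\Psi$, evaluated on it, lies in $\HH(Y)$. The nodes of lateral functions are treated in the same way.
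\end{proof}

\subsection{Proof of Theorem~\ref{omin}}
We use Lion's theorem \cite{Lion}, which builds on Wilkie's theorem of the complement \cite{Wil}. Let $\mathcal G_n$ be $\R$-algebras of smooth functions on $\R^n$ that contain the affine functions and are stable under partial derivatives, composition with affine maps, and inversion of nowhere vanishing functions. Suppose that each fiber of each map $f\in\mathcal G_n^n$ has finitely many regular points. The theorem states that all these functions are then definable in one o-minimal structure.

The domain of a passage map is a product of open intervals. It is the image of a Euclidean space under a diffeomorphism built from $s/\sqrt{1+s^2}$ and $s+\sqrt{1+s^2}$. Compose the passage maps and the restricted analytic functions with such diffeomorphisms. Let $\mathcal G$ be the family generated by these composites and the exponential.

If $f\in\mathcal G_n$ and $x\in A^n$ is real, then $f\circ x\in A$ after a refinement. For inverses, roots and exponentials this is Corollary~\ref{explog}. By Proposition~\ref{mono}, arguments that are finite at $q_*$ can be made finite elements. This covers restricted analytic functions, and passages with $T(q_*)$ finite. If $T(q_*)$ is infinite, Corollary~\ref{explog} lets us prepare the arguments, and Proposition~\ref{tame} applies.

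Suppose that a fiber $f^{-1}(a)$ has infinitely many regular points. Then it has a nonstandard regular point $p$. By Corollary~\ref{explog} there are a real chart, a point $q_*$ and a real $x\in A^n$ with $x(q_*)=p$ and $f\circ x=a$ identically. As $p$ is isolated in the fiber, $x$ is locally constant at $q_*$. It is analytic on a connected neighborhood of $D$, so it is constant. Then $p$ is standard, a contradiction. \qed

\section{Covering the small cycles}

From now on ``definable'' refers to the structure of Theorem~\ref{omin}. We use cell decomposition and definable choice freely \cite{vdD}.

A \emph{box} is an open definable set $B$, containing no cycle, such that the relation ``$x'$ is reached from $x$ by an arc of orbit in $B$'' is definable. The arcs in $B$ then form a definable family, so any open definable subset of a box is a box. Small flow boxes at regular points are boxes. So is the domain of the data in models (I) and (II). Indeed, $\Psi$ defines the relation ``$x'$ follows $x$ after time $T$'', and we can require that every intermediate time also give a point of the domain.

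\begin{proposition}\label{cover}
If $\xi$ has a mild reduction, then finitely many boxes cover $\mathcal C_\eps$ for small $\eps$.
\end{proposition}
\begin{proof}
Small cycles do not meet $\pi(E)$, so they lift to $M\setminus E$. By compactness it suffices to cover their points near each $p\in\pi^{-1}(0)$. We may blow up $p$, or an invariant curve through $p$, and treat the points of the fiber instead. We intersect all boxes with $M\setminus E$. Assume that $p$ is singular.

\emph{Step 1.} Suppose that the spectrum is real, and that $p$ is hyperbolic or lies on a curve of singular points. If the non-zero eigenvalues have the same sign, no cycle passes near $p$. Otherwise we straighten the stable and unstable manifolds and obtain model (I).

\emph{Step 2.} In all other cases there is a smooth formal invariant curve, the \emph{axis}. It is tangent to the real eigendirection if two eigenvalues are non-real, and to the kernel otherwise. Let $\lambda_1,\lambda_2$ be the transverse eigenvalues. If they are non-real and the axis converges, blow it up. All points of the fiber are then regular.

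So we may assume that the restriction of $\xi_p$ to the axis is $(cz^{k+1}+\cdots)\partial_z$, with $c\neq0$ and $k\geq1$. We treat each half-axis separately, and take $z>0$. Choose coordinates $(v,z)$ in which the axis has high contact with $v=0$. Blow up its point on the divisor $n$ times, which replaces $v$ by $z^nv$. At the resulting point $p_n$ the field is
\begin{equation}\label{horn}
\dot z=z^{k+1}\cdot\text{unit},\qquad \dot v=\bigl(B(z)-n\dot z/z\bigr)v+O(z^{n}),
\end{equation}
where the unit depends on $v$ only at order $n-k-1$.

The other points of the fibers are regular if the $\lambda_i$ are non-real. If the $\lambda_i$ are real, the other singular points have eigenvalues $(\lambda_1,\lambda_2-\lambda_1,-\lambda_1)$, up to exchanging the indices. They are hyperbolic if $\lambda_1\neq\lambda_2$. In that case a polynomial change of frame diagonalizes $B$ to high order, and \eqref{horn} becomes model (II). This settles the case of distinct real $\lambda_i$, and with it the other points of the fibers when $\lambda_1=\lambda_2$. Only $p_n$ remains, with $\Re\lambda_1=\Re\lambda_2$.

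\emph{Step 3.} Suppose that the axis lies in no component of $E$. For large $n$ and small $\delta$, the horn $\{|v|\leq1,\ 0<z\leq\delta\}$ does not meet $E$. The field crosses its lateral boundary in one direction only. If $\Re\lambda_1\neq0$ this holds for an adapted norm. If $\Re\lambda_1=0$, we make $B$ conformal up to order $k$, with eigenvalue $\lambda(z)$. On the boundary,
\[
\frac{d}{dt}\log|v|=\Re\lambda(z)-ncz^k+O(z^{k+1}),
\]
which has constant sign for all but one value of $n$. In one direction of time, an orbit in the horn therefore tends to $z=0$ or reaches the disc $z=\delta$. This disc is compact and disjoint from $E$. So no small cycle meets the horn.

\emph{Step 4.} Suppose that the axis lies in a component $E_0=\{v_2=0\}$ of $E$. If $E_0$ is invariant, $B$ is triangular. If not, the axis lies in the analytic curve along which $\xi_p$ is tangent to $E_0$. It then converges, and we take it to be $v=0$. In view of Step 2, $\lambda_1=\lambda_2$ is real in both cases.

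Consider the second case and the linearization along the axis. If $v_2=0$ is not invariant for it, then $v_2$, multiplied by a positive function, solves an equation $\phi''=q(z)\phi$ with $q$ meromorphic.

If $\lim z^2q(z)<-1/4$ (possibly $-\infty$), then by Sturm's theorem $v_2$ changes sign on some fixed interval $[\delta',\delta]$ for every non-zero solution. Follow an orbit starting close to $p_n$ in the direction in which $v$ contracts. It tends to $z=0$, or it traverses $[\delta',\delta]$ with $v$ arbitrarily small and so meets $E_0$. Hence it is not a cycle.

Otherwise the Riccati equation $p'+p^2=q$ has a real formal solution in powers of $z^{1/2}$. Replace $z$ by $z^2$, and move the corresponding invariant line to $v_2=0$ up to high order.

In all the remaining cases, then, $B$ is triangular to arbitrarily high order. Blow up the curve $\{v_2=z=0\}$ repeatedly. This replaces $v_2$ by $zv_2$, and multiplies the upper right entry of $B$ by $z$. The other singular points created are hyperbolic, with eigenvalues $(\lambda_1,\lambda_1,-\lambda_1)$. After finitely many steps we reach model (II), with one of the two conditions required there.
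\end{proof}

\section{Proof of the main theorem}

Fix boxes as in Proposition~\ref{cover}. An arc of orbit has \emph{length} at most $n$ if it is a concatenation of $n$ closed arcs, each contained in a box. These arcs form a definable family, and the condition is stable under small perturbations.

A \emph{sector} is a definable $C^1$ surface $\Sigma$, transverse to $\xi$, with a definable diffeomorphism $(r,s):\Sigma\to(0,r_0)\times(0,1)$, where $r=|x|$. A \emph{ray} is the graph in $\Sigma$ of a definable function $s(r)$. Germs of rays at $r=0$ are ordered by $s$. Two points of ${}^*\R^3$ have the same \emph{type} if they belong to the same standard definable sets.

\begin{lemma}\label{barrier}
Let $L\neq L'$ be rays of $\Sigma$. Suppose that a continuous family of arcs, shrinking to $0$, joins the points of $L$ bijectively to those of $L'$. Then no sufficiently small cycle meets the closed region of $\Sigma$ between $L$ and $L'$.
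\end{lemma}
\begin{proof}
Close one of the arcs by a path across the region. The resulting loop $C$ avoids $0$. It bounds a singular disc made of the smaller arcs, the part of the region cut off by the path, and the origin. A cycle $\Gamma$ contained in a ball around $0$ disjoint from $C$ has linking number zero with $C$.

Suppose that $\Gamma$ meets the closed region. If it meets $L'$ or one of the arcs, then it meets $L$, in finitely many points. Near these points push $L$ slightly away from the region, and let the arcs and $L'$ follow by holonomy. Now $\Gamma$ meets the disc at least once, and only in the open region. All these intersections have the same sign, since $\Sigma$ is transverse to $\xi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{type}
Let $x,x'\in{}^*\Sigma$ lie on a cycle of infinitesimal radius and be joined by an arc of standard length $n$. Then $x$ and $x'$ have the same type.
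\end{lemma}
\begin{proof}
Suppose not. By cell decomposition, after possibly reversing $s$, there is a ray $L_0$ with $x\leq L_0\leq x'$, and one of the inequalities is strict.

Consider the triples $(y,y',\rho)$ where $y\ne y'$ are points of $\Sigma$ joined by an arc of length at most $n$, and $\rho$ is the maximum norm on the shortest such arc. They form a definable set whose projections to $y$ and $y'$ have finite fibers. Partition its germ at the origin into cells fibered over the distance to the origin, compatibly with the positions of $y,y'$ relative to $L_0$. We may assume that both projections are embeddings on each cell. The holonomy along an arc gives a germ of surface in our set. So we may also assume that on each cell $y\mapsto y'$ is locally the holonomy along the shortest arc, which then depends continuously on $y$. Let $G$ be the cell containing the triple of $(x,x')$, the partition being chosen so that its dimension is minimal.

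If $\dim G=1$, its projections are distinct rays through $x$ and $x'$. This contradicts Lemma~\ref{barrier}.

If $\dim G=2$, take a definable curve in $G$ tending to the origin. Its projections are rays $L<L_0<L'$. Holonomy preserves the orientation of $\Sigma$, and maps $L$ to $L'$ preserving the direction towards $0$. So it maps each side of $L$ to the same side of $L'$. Join our triple to the curve by an infinitesimal path in $G$ that meets the curve only at its end. By injectivity, the projected paths meet $L$ and $L'$ only at their ends. Hence $x<L$ implies $x'<L'$. So either $L\leq x<L'$ or $L<x'<L'$, and Lemma~\ref{barrier} is contradicted again.
\end{proof}

\begin{proposition}\label{length}
All sufficiently small cycles have length bounded by a fixed integer.
\end{proposition}
\begin{proof}
Let $S$ be the set of points at which an orbit leaves one of the boxes. It is definable and meets each compact arc in a finite set, so $\dim S\leq2$. Every small cycle meets $S$. Along such a cycle, consecutive points of $S$ are joined by arcs of length at most two. So the first return to $S$ is given by a definable partial map $P$.

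Near $0$, the set $S$ is a finite union of sectors and of curves not tangent to $\xi$. Each of these curves lies in a sector. So finitely many sectors, say $\nu$, cover $S$.

If the proposition fails, there is a cycle $\Gamma$ of infinitesimal radius on which $P$ has infinite period. Among $\nu+1$ consecutive points of $\Gamma\cap S$, two lie in the same sector $\Sigma$. Call them $x$ and $P^n(x)$, with $1\leq n\leq\nu$. Let $Y$ be the standard definable set of the $y\in\Sigma$ such that $P^n(y)\in\Sigma$ and the coordinates of $P^n(y)-y$ have the same signs as those of $P^n(x)-x$. By Lemma~\ref{type}, $P^n$ maps ${}^*Y\cap\Gamma$ into itself. By internal induction, the whole periodic orbit of $x$ under $P^n$ lies in ${}^*Y$. No coordinate can be strictly monotone along a periodic orbit. Hence $P^n(x)=x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{length}, the cycles of radius less than some $\eps_0$ form a definable family. Choose definably one point on each of them. This gives a set $Q$ of dimension at most two, on which the radius is a definable function.

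On any cell of $Q$ the period is lower semicontinuous, and hence continuous at a dense set of points. Continuity at a point $q$ is a definable condition: it says that the nearby cycles of the cell meet a small transverse disc at $q$ exactly once. So we can decompose $Q$ into cells on which the period is continuous, using the radius as first coordinate. For small $\eps$, each cell over $(0,2\eps)$ is a product $(0,2\eps)$ or $(0,2\eps)\times(0,1)$.

Over each cell, the flow parametrized by fractions of the period is a continuous injection of the product of $\mathbb S^1$ with the cell. For two-dimensional cells it is an open embedding, by invariance of domain. For one-dimensional cells, its restriction over $(0,\eps]$ extends to a continuous injection of a closed disc, sending the center to $0$. So it is an embedding too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dulac}]
Part (a) holds because every cycle in $\mathcal C_\eps$ belongs to a continuous family of cycles. In case (c), blow up the origin. At each singular point the eigenvalue transverse to the divisor is non-zero, and so is one of the other two. So the reduction is mild.

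In case (b), finitely many point blowing-ups make all linear parts non-nilpotent. This is proved in \cite{CCS} for non-dicritical singularities and in \cite{Ben} in general. Suppose that zero is a double eigenvalue at some resulting point. If the kernel has dimension two, blowing up the point creates a line of singular points, which is excluded. Otherwise the restriction to the formal center surface is a planar field with non-zero nilpotent linear part. Blow up and pass to the point given by the kernel, where the eigenvalues are unchanged. After at most two such steps the planar field has zero linear part, and we are in the previous case. So no double zero occurs, and the blowing-ups at real points give a mild reduction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ATW} D. Abramovich, M. Temkin, J. W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).
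\bibitem{ACR} C. Alonso-Gonz\'alez, F. Cano, R. Rosas, \emph{Infinitesimal Poincar\'e--Bendixson problem in dimension three}, arXiv:1212.2134.
\bibitem{AS} C. Alonso-Gonz\'alez, F. Sanz S\'anchez, \emph{Stratification of three-dimensional real flows I: Fitting domains}, arXiv:2207.01662.
\bibitem{Aul} B. Aulbach, \emph{A classical approach to the analyticity problem of center manifolds}, Z. Angew. Math. Phys. 36 (1985).
\bibitem{Ben} R. Benazic, \emph{A resolution theorem for absolutely isolated singularities of holomorphic vector fields}, Bol. Soc. Brasil. Mat. 28 (1997).
\bibitem{BZ} M. Bobie\'nski, H. \.Zo\l\c adek, \emph{A counterexample to a multidimensional version of the weakened Hilbert's 16th problem}, arXiv:math/0602099.
\bibitem{BV} A. Borichev, A. Volberg, \emph{The finiteness of limit cycles, and uniqueness theorems for asymptotically holomorphic functions}, Algebra i Analiz 7 (1995).
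\bibitem{CCS} C. Camacho, F. Cano, P. Sad, \emph{Absolutely isolated singularities of holomorphic vector fields}, Invent. Math. 98 (1989).
\bibitem{CMS} N. Corral, M. Mart\'in Vega, F. Sanz S\'anchez, \emph{Surfaces with central configuration and Dulac's problem for a three dimensional isolated Hopf singularity}, arXiv:2401.16484.
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.
\bibitem{DS} L. van den Dries, P. Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. 81 (2000).
\bibitem{Eca} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.
\bibitem{Ily} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin, P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. 636 (2009).
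\bibitem{Lion} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic 67 (2002).
\bibitem{MR} B. Malgrange, J.-P. Ramis, \emph{Fonctions multisommables}, Ann. Inst. Fourier 42 (1992).
\bibitem{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).
\bibitem{OAI} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, github.com/openai/math.
\bibitem{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006).
\bibitem{Shi} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967).
\bibitem{Wil} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. 5 (1999).
\end{thebibliography}
\end{document}
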